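\documentclass[11pt]{article}
\usepackage{amssymb,amsthm}
\usepackage[leqno]{amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}
\newcommand{\XX}{\mathbb X}\newcommand{\YY}{\mathbb Y}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}\newcommand{\IV}{I\mathcal V_\tau}
\newcommand{\db}{\bar\partial}\newcommand{\ar}{\mathsf a}
\renewcommand{\a}{\alpha}\renewcommand{\b}{\beta}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
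\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\im}{im}\DeclareMathOperator{\inte}{int}

\title{Complex structures on the compactified moduli spaces of
Hermitian-Yang-Mills connections and coupled vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Tian and Yang proved that the moduli space of ideal coupled vortices on a
compact K\"ahler manifold is compact. We prove that it is a compact complex
space. The manifold may have any dimension and need not be algebraic, and
reducible solutions are included. In particular the Donaldson-Uhlenbeck
compactification of the moduli space of Hermitian-Yang-Mills connections is a
complex space, which was a conjecture even for K\"ahler surfaces. As an
application we bound the singular set of a polystable reflexive sheaf in terms
of its rank and energy.
\end{abstract}

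\section{Introduction}

By the Donaldson-Uhlenbeck-Yau theorem, irreducible Hermitian-Yang-Mills (HYM)
connections over a compact K\"ahler manifold correspond to stable holomorphic
bundles, so their moduli space is a complex space. Gauge theory compactifies
it by adding ideal connections. On surfaces this is due to Uhlenbeck and
Donaldson (see \cite{DK}), and in higher dimensions to Tian \cite{T}. An ideal
connection is a singular HYM connection together with an analytic cycle of
codimension 2 which records the lost energy. The construction uses weak limits
and gives only a topological space. This paper extends the complex structure
over the ideal points.

We work with the coupled vortex equations of Garc\'{\i}a-Prada \cite{GP}. Let
$(M,\omega)$ be a compact connected K\"ahler manifold of dimension $m\geq2$.
For integrable unitary connections $A_j$ on Hermitian bundles $E_j$ of rank
$r_j$, and a section $\phi$ of $\Hom(E_2,E_1)$, the equations are
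\begin{equation}\label{vortex}
\db\phi=0,\qquad i\Lambda F_{A_1}+\tfrac12\phi\phi^*=\tfrac\tau2,\qquad
i\Lambda F_{A_2}-\tfrac12\phi^*\phi=\tfrac{\tau'}2 .
\end{equation}
The Chern-Weil formula relates $\tau$ and $\tau'$. We allow $r_2=0$, which is
the HYM equation. If $r_2>0$ we assume $\tau>\tau'$, as in \cite{TY};
otherwise $\phi=0$ and the equations decouple. The main theorem of Tian and
Yang \cite{TY} says that the moduli space $\IV$ of ideal solutions is compact.
A point $p\in\IV$ consists of two reflexive sheaves $\cE_1,\cE_2$, a solution
of (\ref{vortex}) on them, and a cycle. We write $Z(p)$ for the union of the
singular sets of the sheaves and the support of the cycle.

Complex structures on such compactifications have been obtained by algebraic
geometry. For HYM connections this was done by J.~Li \cite{Li} on polarized
surfaces, by Greb, Sibley, Toma and Wentworth \cite{GSTW} on polarized
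projective manifolds, and by Chen and Wentworth \cite{CW} for
multipolarizations. On a general K\"ahler manifold, Buchdahl and Schumacher
\cite{BSc} constructed the moduli space of smooth polystable bundles. That the
Donaldson-Uhlenbeck compactification is a complex space on every compact
K\"ahler surface is a folklore conjecture; see \cite{BTT1,BTT2,Z}. Zhou
\cite{Z} recently proved that Uhlenbeck limits on K\"ahler surfaces are
realized in flat families, deduced boundedness of semistable sheaves there, and
recorded the conjecture as open. We prove it in all dimensions, for the whole
space of ideal solutions.

\begin{theorem}\label{main}
The space $\IV$, with its weak topology, has a natural structure of a compact
weakly normal complex space, with the following properties.
\begin{enumerate}
\item The set $\{(p,x):x\in Z(p)\}$ is analytic in $\IV\times M$, and the
reducible solutions form an analytic subset of $\IV$.
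\item The maps $\det\cE_j:\IV\to\Pic(M)$ are holomorphic.
\item Near a smooth irreducible solution, $\IV$ is the weak normalization of
the Kuranishi space.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{closure}
Consider the moduli space of smooth solutions, or of smooth irreducible
solutions, of (\ref{vortex}) on given bundles. Either determinant, or both,
may be fixed. Its closure in $\IV$ is a compact complex space which contains
it as a dense Zariski open subset.
\end{theorem}

For $r_2=0$ and $m=2$ this is the conjecture above. For $r_2=1$ and $\cE_2$
trivial it applies to the compactification of the space of vortices in
\cite[Theorem 1.3]{TY}.

Tian and Yang asked, at the end of Section 4 of \cite{TY}, for bounds on the
measure of the singular set of a reflexive sheaf. Such control is also named
in \cite{GSTW} as a missing ingredient in the nonprojective case.

\begin{theorem}\label{bounded}
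Fix $r$ and $\Lambda_0$, and consider the polystable reflexive sheaves $\cE$
of rank $r$ on $M$ whose admissible HYM connection has
$\int_M|F|^2\leq\Lambda_0$.
\begin{enumerate}
\item The sum of the volumes of the irreducible components of the singular set
of $\cE$, each taken in its own dimension, is bounded by a constant
$c(M,\omega,r,\Lambda_0)$.
\item There are a complex manifold $T$, a compact set $T_0\subset T$ and a
coherent sheaf on $T\times M$ such that every such $\cE$ is the double dual of
its restriction to $\{t\}\times M$ for some $t\in T_0$.
\end{enumerate}
\end{theorem}

The proof uses no flat families of sheaves. Outside a neighborhood of its
singular locus, we describe an ideal solution by its holomorphic structure and
by a $\db$-primitive $R$ of its second Chern current. The form $R$ remembers
where the energy has concentrated. From these data we compute polynomials
which bound the poles of local meromorphic frames. Cauchy's formula then
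recovers the data on a larger set, holomorphically. This gives a finite
dimensional local model, whose quotient by a reductive group is a chart of
$\IV$.

Several ideas are borrowed. Local polynomials with holomorphic traces come
from Barlet's construction of the cycle space \cite{Ba}, and finite
dimensionality through a compact holomorphic map comes from Douady \cite{Do}.
Describing instantons by jumping lines is classical (see \cite{D}), as is the
use of pseudoconcavity in the manner of Andreotti. Pairs made of a connection
and a primitive of its Chern form appear in the theory of string algebroids
\cite{GRT}. Lemmas \ref{normal}(3) and \ref{orbits} are singular analogues of
results in \cite{BSc}.

Some questions remain. We do not prove that $\IV$ is K\"ahler, or that it is
projective when $M$ is polarized. We do not construct a nonreduced structure.
The constant in Theorem \ref{bounded} comes from compactness and is not
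effective.

Section 2 recalls ideal coupled vortices and dimensional reduction. Section 3
describes the data which present an ideal solution. Section 4 proves the three
theorems, assuming two extension theorems whose proofs are given in Section 5.

\section{Ideal coupled vortices and dimensional reduction}

A {\em triple} $\cT=(\cE_1,\cE_2,\phi)$ consists of two reflexive sheaves and
a map $\phi:\cE_2\to\cE_1$. We put $\cE=\cE_1\oplus\cE_2$ and $r=r_1+r_2$, and
regard $\phi$ as an endomorphism of $\cE$. Frames, connections and
isomorphisms always respect the splitting. The set $S$ where $\cE$ is not
locally free is analytic of codimension at least 3. An {\em ideal triple} is a
pair $(\cT,C)$, where $C$ is an effective analytic cycle of codimension 2. Its
{\em singular locus} is $Z=S\cup|C|$.

If $r_2>0$, let $\tilde M=M\times\PP^1$. The map $\phi$ defines an
$SU(2)$-equivariant extension $\tilde\cE$ of $\cE_2\boxtimes\cO(2)$ by
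$\cE_1\boxtimes\cO$. For a product K\"ahler form $\tilde\omega$ determined by
$\tau-\tau'$, solutions of (\ref{vortex}) correspond to invariant
Hermitian-Einstein metrics on $\tilde\cE$ \cite{GP}. The two energy densities
differ by a constant \cite[Lemma 2.1]{TY}. Invariant holomorphic subbundles of
$\tilde\cE$ correspond to subtriples. If $r_2=0$ we put $\tilde M=M$ and
$\tilde\cE=\cE$. A tilde on a subset of $M$ denotes its preimage in
$\tilde M$. We call $\cT$ {\em polystable} if $\tilde\cE$ is slope polystable.
The parameters $\tau,\tau'$ are fixed and determine the slope $\mu$ of
$\tilde\cE$.

We use three results of Bando and Siu \cite{BS}. A Hermitian-Einstein bundle of
finite energy, defined off a closed set of finite Hausdorff measure in real
codimension 4, extends to a reflexive sheaf, and the metric extends smoothly
over the locally free part. Local holomorphic sections have locally bounded
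norm. A reflexive sheaf has such an {\em admissible} metric if and only if it
is polystable. By the Bochner formula, a nonzero holomorphic section of such a
sheaf of degree $\leq0$ is therefore parallel, and the degree is $0$.

\begin{lemma}\label{HK}
A triple carries a finite energy solution of (\ref{vortex}) if and only if it
is polystable, and the solution is unique up to unitary equivalence. A
morphism between two such triples is parallel, and its adjoint is a morphism.
\end{lemma}
\begin{proof}
A morphism induces an equivariant holomorphic map on $\tilde M$, which is
parallel. This gives the last assertion, and polar decomposition gives
uniqueness. Two admissible metrics on $\tilde\cE$ differ by a parallel
endomorphism. Hence the $SU(2)$-average of one of them is again
Hermitian-Einstein, which gives existence.
\end{proof}

Thus $\IV$ is the set of isomorphism classes of polystable ideal triples with
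given ranks, given integral first Chern classes and given total energy. The
total energy is the mass of the {\em energy measure}
$e_\tau(A,\phi)\,dv+8\pi^2H^{2m-4}\lfloor C$, where $A=A_1\oplus A_2$ and
$e_\tau$ is the Yang-Mills-Higgs density. This agrees with \cite{TY}, because
bundles with the same rank and first Chern class are isomorphic off a
$(2m-4)$-skeleton. We allow any value of the total energy, since the value
plays no role in the compactness proof.

We say that $p_i\to p$ if the energy measures converge weakly and the
following holds for each compact $L\subset M\setminus Z(p)$: the sets $Z(p_i)$
eventually miss $L$, and $(A_i,\phi_i)\to(A,\phi)$ smoothly near $L$ in
suitable unitary gauges.

\begin{proposition}[{\cite[Theorem 1.1]{TY}}]\label{compact}
Every sequence in $\IV$ has a convergent subsequence, and limits are unique.
\end{proposition}

In \cite{TY} smooth convergence is asserted off a closed set of finite
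$H^{2m-4}$-measure. It holds off $Z(p)$ for the following reason. By the
$\varepsilon$-regularity theorem \cite[Theorem 5.1]{TY} and monotonicity, an
ideal solution with small scaled energy on a ball has no singular point on a
smaller ball, and satisfies the usual a priori estimates there. The limit
measure is smooth off $Z(p)$, so this applies near each point outside $Z(p)$.

The topology has a countable base. A basic set is given by an open condition
on the energy measure, and an open condition on $(A,\phi)$ over a compact
domain which is taken from a countable family and misses the singular locus.
Hence $\IV$ is compact and metrizable.

A {\em connection} on a holomorphic bundle will be a smooth connection with
$(0,1)$-part $\db$, and $F$ will be the $(1,1)$-part of its curvature. Put
\begin{gather*}
q(\nabla)=\tfrac1{8\pi^2}\tr(F\wedge F),\qquad
\cs(\nabla_1,\nabla_2)=\tfrac1{8\pi^2}\tr\big((\nabla_1-\nabla_2)\wedge(F_1+F_2)\big),\\
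\ar(\nabla_1,\nabla_2,\nabla_3)=\tfrac1{8\pi^2}
\tr\big((\nabla_2-\nabla_1)\wedge(\nabla_3-\nabla_1)\big).
\end{gather*}
In a holomorphic frame, $F$ is $\db$ of the connection form. It follows that
\begin{equation}\label{cs}
\begin{gathered}
\db\cs(\nabla_1,\nabla_2)=q(\nabla_1)-q(\nabla_2),\\
\cs(\nabla_1,\nabla_2)+\cs(\nabla_2,\nabla_3)+\cs(\nabla_3,\nabla_1)
=-\db\,\ar(\nabla_1,\nabla_2,\nabla_3).
\end{gathered}
\end{equation}
The pairing $\tr(\xi\wedge\eta)$ on 1-forms is alternating, so $\ar$ is an
alternating 2-cocycle on the affine space of connections.

\begin{lemma}\label{charge}
For $p\in\IV$ the current $T(p)=q(A)+[C]$ is closed and depends weakly
continuously on $p$. Its class lies in a fixed lattice, and so is locally
constant. This class, the ranks and the first Chern classes determine the
total energy.
\end{lemma}
\begin{proof}
The corresponding current $\tilde T(p)$ on $\tilde M$ is closed
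\cite[Proposition 2.3.1]{T}, and $T(p)$ is its average over $\PP^1$. On
$M\setminus S$ the class of $T(p)$ is $[C]-\mathrm{ch}_2(\cE)$, and removing
$S$ does not change $H^4(M,\mathbb Z)$. Up to fixed constants, the energy
measure is the trace measure of $\tilde T(p)$. This gives the last assertion.
If $p_i\to p$, a weak limit of $\tilde T(p_i)-\tilde T(p)$ is closed, has
order zero and is supported on $\tilde Z(p)$. By the support theorem it is a
linear combination of the components of codimension 2. Its trace measure is
zero, so it vanishes.
\end{proof}

\section{Presentations of ideal triples}

Fix $p_0=(\cT_0,C_0)\in\IV$, with solution $(A_0,\phi_0)$, Hermitian bundle
$E_0$ and singular locus $Z_0$. Fix a smooth closed $(2,2)$-form $\theta$ in
the class of $T(p_0)$.

A {\em cylinder} is a closed polydisc $\bar\Delta^{m-1}\times\bar\Delta$ in a
chart, with coordinates $(t,\zeta)$ and projection $\pi(t,\zeta)=t$. Its
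{\em rim} is $\{|\zeta|=1\}$ and its {\em shell} is
$\{\frac12\leq|\zeta|\leq1\}$. Almost every line through a given point meets
$Z_0$ nowhere else. So every point is the center of arbitrarily small
cylinders whose shells miss $Z_0$. Also, every point of a cylinder which is
not on $Z_0$ lies in a thin, slightly tilted cylinder which misses $Z_0$.

Let $(\cT,C)$ be an ideal triple whose singular locus misses the shell of a
cylinder, and let $f$ be a holomorphic frame of $\cE$ near the shell. Use $f$
to glue $\cE$ to the trivial bundle on $\{|\zeta|>\frac12\}\cup\{\infty\}$.
This gives a sheaf $\bar\cE$ on $\Delta^{m-1}\times\PP^1$. Assume that it is
trivial on some fiber which misses $S$. Off $\pi(S)$, the complex
$R\pi_*\bar\cE(-1)$ is locally given by a square matrix. Its determinant
defines the {\em jumping divisor} $J$, which extends across the set $\pi(S)$
of codimension $\geq2$. Over the complement of $J\cup\pi(S)$ the fibers are
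trivial, so $\bar\cE$ has a unique holomorphic frame $e$ equal to $f$ at
$\zeta=\infty$. By reflexivity $e$ is a frame over the whole complement of
$J$. In particular the divisor $J+\pi_*C$ contains $\pi(Z)$.

A {\em box} $B$ is a cylinder with such a frame $f^0$ for $\cT_0$, and with
coordinates $t=(z,w)\in\Delta^{m-2}\times\Delta$, such that the divisor
$J+\pi_*C_0$ misses $\{|w|\geq\frac12\}$. The divisor is then defined by a
monic polynomial $P^0(z,w)$ in $w$. The {\em collar}
$\{\max(|w|,|\zeta|)\geq\frac12\}$ misses $Z_0$. All these data are to be
defined slightly beyond the closed box. We write $B(\lambda)$ for the
concentric open polydisc of radius $\lambda$.

\begin{lemma}\label{boxes}
There are finitely many boxes $B_\a$ and a finite open cover of $M$ by sets
$N$ with the following property. For each $N$ there is a set $I_N$ of indices
such that $\bar N\subset B_\a(\frac12)$ for $\a\in I_N$, and such that the
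$P^0_\a$, $\a\in I_N$, have common zero set $Z_0$ near $\bar N$.
\end{lemma}
\begin{proof}
Take a cylinder centered at $x$ whose shell misses $Z_0$. The summands of
$\cE_0$ are trivial near the shell, by the Oka-Grauert principle. Let
$x'\notin Z_0$ be near $x$. Tilt the cylinder slightly so that the disc
through $x'$ misses $Z_0$. Multiply the frame by a function of $\zeta$ so that
it extends to a frame on this disc. The resulting divisor misses $\pi(x')$.
Thus the preimages of all these divisors intersect in $Z_0$ near $x$, and
finitely many of them suffice. For each of these, choose $w$ generically and
shrink the base of the cylinder to obtain a box. Finally use the compactness
of $M$.
\end{proof}

We now fix compact sets $K_*\subset K\subset M\setminus Z_0$, in this order.
\begin{itemize}
\item[(K1)] Each point of $\overline{B_\a(\frac12)}\cap\overline{B_\b(\frac12)}$
is interior to a cylinder in $B_\a(\frac34)\cap B_\b(\frac34)$ whose rim lies
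in $\inte K_*$.
\item[(K2)] $K$ is a connected smooth domain whose interior contains $K_*$ and
all the collars. Each point of $K_*\cap\overline{B_\a(\frac34)}$ is interior
to a cylinder in $B_\a\cap\inte K$ whose rim lies inside the shell of $B_\a$.
\end{itemize}
Finitely many cylinders suffice in each case. Since the $B_\a(\frac12)$ cover
$M$, we also have:
\begin{itemize}
\item[(K3)] Each point of $M\setminus Z_0$ is interior to a cylinder in
$M\setminus Z_0$ whose rim lies in $\inte K$.
\end{itemize}

A {\em potential} for an ideal triple, with a connection $\nabla$ on
$\cE|_{M\setminus S}$, is a $(2,1)$-current $R$ on $M\setminus S$ such that
\begin{equation}\label{pot}
\db R=q(\nabla)+[C]-\theta .
\end{equation}
Then $R+\cs(\nabla',\nabla)$ is a potential for $\nabla'$. By Scheja's theorem
\cite{Sch}, the local cohomology of a vector bundle along an analytic set of
codimension $k$ vanishes in degrees less than $k$. So
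$H^i(M,\Omega^2)\to H^i(M\setminus S,\Omega^2)$ is bijective for $i=1$ and
injective for $i=2$. This has two consequences. First, an ideal solution $p$
has a potential exactly when $T(p)$ is cohomologous to $\theta$. Green's
operator then gives one which is smooth off $Z(p)$; we fix such an $R_0$ for
$p_0$. Second, two potentials for $\nabla$ which are smooth near a compact set
differ there by a smooth $\db$-closed form defined on all of $M$.

Let $L\subset M\setminus Z_0$ be a compact smooth domain. Let $\cH^s(L)$ be
the Sobolev space $H^s$ of $(2,1)$-forms on $L$, divided by the closure of the
restrictions of smooth $\db$-closed forms on $M$. Suppose that an ideal triple
has singular locus disjoint from $L$, and let $u:E_0\to\cE$ be a smooth
isomorphism near $L$. Choose $\nabla$ so that $u^*\nabla=A_0+a$ near $L$, with
$a$ of type $(0,1)$. If there is a potential $R$ which is smooth near $L$, we
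call
$$x=\big(a,\ u^{-1}\phi u-\phi_0,\ [R-R_0]\big)\in
\XX^s(L):=H^s\oplus H^s\oplus\cH^s(L)$$
a {\em presentation} of the ideal triple over $L$. It depends only on $u$. A
change of $u$ changes $x$ holomorphically, through a term $\cs$, with the loss
of one derivative. We fix $s$ large enough for all the losses below. If
$p_i\to p$, and $p$ has a presentation over $L$, then for large $i$ the $p_i$
have presentations converging to it. This follows from Lemma \ref{charge} and
interior estimates for Green's operator.

\begin{lemma}\label{hartogs}
\begin{enumerate}
\item A section over $\inte K$ of a reflexive sheaf on $M$ extends uniquely to
$M$. The same holds for $\tilde K\subset\tilde M$.
\item A presentation over $K$ determines the ideal triple up to isomorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) On a box the sheaf is the kernel of a map of free sheaves. By Hartogs'
theorem the section extends from the collar to the box. By (K2) and the
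identity theorem, this extension agrees with the given section on
$K_*\cap B_\a(\frac34)$. By (K1) the extensions agree on the overlaps of the
$B_\a(\frac12)$. The resulting global section equals the given one on the
connected set $\inte K$. On $\tilde M$ the proof is the same, with a
parameter.

(2) By (1) the triple is determined. Suppose that the cycles $C$ and $C'$ give
the same presentation. In a box let $\kappa(w,\zeta)$ be a compactly supported
cutoff function equal to 1 for $|w|,|\zeta|\leq\frac34$. Test (\ref{pot}) on
$h\kappa\psi(z)\,dz\wedge d\bar z$. Here $h$ is holomorphic,
$dz=dz_1\wedge\dots\wedge dz_{m-2}$, and $\psi$ has compact support off the
projection of $S$. The $\db$ of this form is supported in the collar. Hence
$\int_{C-C'}h\psi\,dz\wedge d\bar z=0$. Both cycles are finite over the
$z$-polydisc and the functions $h$ separate points, so $C=C'$ in the box.
\end{proof}

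\begin{lemma}\label{frames}
Let $D\subset\inte L$ be a product of closed discs and annuli in a chart, and
let $f^0$ be a holomorphic frame of $\cE_0$ near $D$. For small $a$ there is a
frame $f(a)$ near $D$, depending holomorphically on $a$, with $f(0)=f^0$,
which is holomorphic for $\db_{A_0}+a$ whenever this operator is integrable.
\end{lemma}
\begin{proof}
This is the usual proof of the integrability theorem \cite[\S2.2.2]{DK}. In
the frame $f^0$, cut off the first component $a_1$ in the first variable.
Solve $g=1-T_1(a_1g)$ by a Neumann series, where $T_1$ is the Cauchy transform
in that variable. After the gauge transformation $g$ we have $a_1=0$ near $D$,
and in the integrable case the other components are holomorphic in the first
variable. Repeat with the other variables.
\end{proof}

The following extension theorem is the main step. We postpone its proof to
Section 5. Fix a point $o\in\inte K_*$.

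\begin{theorem}\label{extend}
Let $K'\subset M\setminus Z_0$ be a compact smooth domain containing $K$, and
let $s'$ be any integer. There is a holomorphic map $\cI$ from a neighborhood
of $0$ in $\XX^s(K)$ to $\XX^{s'}(K')$, with $\cI(0)=0$, which takes each
presentation to a presentation of the same ideal triple. If $u$ and $v$ are
the two isomorphisms involved, then $u^{-1}v(o)$ is given by a holomorphic
function on this neighborhood, equal to $1$ at $0$.
\end{theorem}

Next we fix the gauge. By Lemma \ref{HK}, the algebra $\cA=\End(\cT_0)$
consists of parallel endomorphisms and is closed under adjoints. Its group of
units $G$ is the complexification of its unitary group $U$.

Using (K3), cover $K$ by the interiors of finitely many cylinders
$D_i\subset M\setminus Z_0$ with rims in $\inte K$. From now on $K'$ contains
the $D_i$ in its interior. Choose $\psi_j\in C_c^\infty(\inte D_j)$ with
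$\sum\psi_j=1$ near $K$. Let $\mathcal C^1$ be the Hilbert space of families
$c=(c_{ij},c_i)$ of class $H^{s+1}$ on the $D_i$, where $c_{ij}$ is an
endomorphism respecting the splitting and $c_i$ maps the second summand to the
first. We define the norms using $A_0$.

Suppose that an ideal triple has singular locus disjoint from $K$, and that
$u_i:\cE_0\to\cE$ are holomorphic isomorphisms over $\inte D_i$. Put
$$c_{ij}=\psi_j(u_i^{-1}u_j-1),\qquad c_i=u_i^{-1}\phi u_i-\phi_0 .$$
If $c$ is small in $\mathcal C^1$, then
\begin{equation}\label{glue}
u=\sum_j\psi_ju_j=u_i\Big(1+\sum_jc_{ij}\Big)
\end{equation}
is a smooth isomorphism near $K$. Let $\rho$ be the last component of the
presentation by $u$, assuming there is one, and put
$$y=(c,\rho)\in\YY:=\mathcal C^1\oplus\cH^s(K).$$
Computing with (\ref{glue}) on each $D_i$ and patching with the $\psi_i$, we
see that this presentation is $x(y)$ for a holomorphic map $x$ defined near
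$0\in\YY$. Replacing $u_i$ by $u_ig^{-1}$, with $g\in G$, replaces $y$ by
$g\cdot y=(gcg^{-1},\rho)$. Indeed $g$ is parallel, so $\nabla$ does not
change.

Let $\mathcal C^0$ be the space of families $(f_i)$ of holomorphic
endomorphisms of $\cE_0$ of class $H^{s+1}$ on $D_i$, and define
$$\delta:\mathcal C^0\to\mathcal C^1,\qquad
\delta f=\big(\psi_j(f_j-f_i),\ \phi_0f_i-f_i\phi_0\big).$$
We call $y$ a {\em normal form} if $c\perp\im\delta$. Since $\im\delta$ is a
bimodule over $\cA$, and $\cA$ is closed under adjoints, $(\im\delta)^\perp$
is also a bimodule.

\begin{lemma}\label{normal}
\begin{enumerate}
\item The map $\delta$ has closed range and kernel $\cA$.
\item For large $s'$ there is a holomorphic map $\Gamma$ from a neighborhood
of $0$ in $\XX^{s'}(K')$ to $\YY$, with $\Gamma(0)=0$, which takes each
presentation to a normal form of the same ideal triple. The change of gauge
depends holomorphically on the presentation.
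\item If $y,y'$ are small normal forms, the morphisms $\cT_y\to\cT_{y'}$ are
exactly the maps $u_i'gu_i^{-1}$ with $g\in\cA$ and $gc=c'g$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The $L^2$ means of a holomorphic function on the circles
$|\zeta|=\mathrm{const}$ increase with the radius. So its Sobolev norm on
$D_i$ is controlled by its norm near the rim, where $\sum\psi_j=1$. Hence
$$\|f\|\leq C\|\delta f\|+C\sum_j\|\psi_jf_j\|_{H^{s+1}}.$$
The last term is compact in $f$, so the range is closed. If $\delta f=0$, the
$f_i$ define an endomorphism of $\cT_0$ on $K$. It extends to $M$ by Lemma
\ref{hartogs}. The extension equals $f_i$ near the rim, hence on $D_i$.

(2) Lemma \ref{frames} gives initial maps $u_i$. Replace them by
$u_i(1+f_i)$, with $f\perp\cA$. The linearization of $c$ in $f$ is $\delta$.
By (1) and the implicit function theorem, $c\perp\im\delta$ has a unique small
solution $f$, and it is holomorphic in the presentation.

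(3) Given a morphism $\gamma$, put $g_i=u_i'^{-1}\gamma u_i$. By (\ref{glue}),
$g_i$ is of class $H^{s+1}$ near the rim, hence on $D_i$. The compatibility of
the $g_i$ reads
$$\delta g=(g_ic_{ij}-c'_{ij}g_j,\ g_ic_i-c_i'g_i).$$
Write $g=g^0+g^\perp$ with $g^0\in\cA$. The contribution of $g^0$ to the right
side is orthogonal to $\im\delta$. Therefore
$\|\delta g^\perp\|\leq C(\|c\|+\|c'\|)\|g^\perp\|$, and (1) gives
$g^\perp=0$. The converse follows from Lemma \ref{hartogs}.
\end{proof}

\section{The complex structure on the moduli spaces}

Let $\cY\subset\YY$ be the set of small normal forms of ideal triples. We do
not assume any stability. Our second extension theorem, also proved in Section
5, is the following.

\begin{theorem}\label{analytic}
Near $0$, the set $\cY$ is a closed analytic subset of a finite dimensional
complex submanifold of $\YY$. Moreover:
\begin{enumerate}
\item $\{(y,x):x\in Z(y)\}$ is analytic in $\cY\times M$;
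\item the determinants of the two summands of $\cE_y$ form holomorphic
families of line bundles;
\item if $\cY'\to\cY$ is a resolution, there is a coherent sheaf on
$\cY'\times M$ whose restrictions to the fibers have the $\cE_y$ as double
duals.
\end{enumerate}
\end{theorem}

Let $V\subset\YY$ be the span of the $G$-translates of the tangent space to
this submanifold at $0$. It is a finite dimensional representation of $G$. The
orthogonal projection $\mathrm{pr}:\YY\to V$ is equivariant and embeds $\cY$
near $0$, with $\|y\|\leq2\|\mathrm{pr}\,y\|$. We thus regard $\cY$ as a
closed $U$-invariant analytic subset of a small ball $V_\varepsilon$.

If $y\in\cY$ and $gy\in V_\varepsilon$, then $gy\in\cY$. To see this, write
$g=k\exp\xi$ with $k\in U$ and $\xi$ Hermitian. The norm of $\exp(t\xi)y$ is
convex in $t$, so this path stays in $V_\varepsilon$ for $0\leq t\leq1$. The
set of $t$ for which it lies in $\cY$ is open and closed. (This is Heinzner's
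orbit convexity \cite{H}.) By Lemmas \ref{hartogs} and \ref{normal}, two
points of $\cY$ give isomorphic ideal triples exactly when they lie in one
$G$-orbit.

Let $\varpi:V\to V/\!\!/G$ be the algebraic quotient. We use the following
standard facts \cite{KN,Sn}. Each fiber contains one closed orbit, which lies
in the closure of every orbit in the fiber and contains the vectors of least
norm. These vectors tend to $0$ as the fiber tends to that of $0$. Over an
open set of $V/\!\!/G$, a closed invariant analytic set has analytic image,
and invariant holomorphic functions on it descend to the image. Over a small
neighborhood of $\varpi(0)$ every orbit meets $V_\varepsilon$, so $G\cY$ is
closed and analytic there. Hence $Q=\varpi(\cY)$ is analytic near $\varpi(0)$.
We shall identify it with a neighborhood of $p_0$.

Suppose that $y_i\to0$ in $\cY$. By Theorem \ref{extend} and a diagonal
argument, the ideal triples $(\cT_i,C_i)$ have presentations over an
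exhaustion of $M\setminus Z_0$ which tend to $0$ smoothly on compact sets. We
use these in the next three lemmas.

\begin{lemma}\label{sub}
Let $\cF_i\subset\tilde\cE_i$ be saturated subsheaves of rank $k>0$ and slope
at least $\mu$. Along a subsequence they have slope $\mu$ and converge
smoothly, on compact subsets of $\tilde M\setminus\tilde Z_0$, to a parallel
subbundle of $\tilde E_0$.
\end{lemma}
\begin{proof}
Give $L_i=\det\cF_i$ a metric with harmonic Chern form $\eta_i$. Let $s_i$ be
the section of $L_i^{-1}\otimes\Lambda^k\tilde\cE_i$ given by the inclusion.
Put $v_i=\log|s_i|^2$, using the metric of $\tilde E_0$, and normalize by
$\sup_{\tilde K}v_i=0$. On each compact set $dd^cv_i\geq\eta_i-c\tilde\omega$.
The maximum principle on the discs of (K3) then gives
$v_i\leq c'(1+\|\eta_i\|)$ on each compact set.

Suppose that $\|\eta_i\|\to\infty$. The functions $v_i/\|\eta_i\|$ are locally
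bounded above and have supremum $0$ on $\tilde K$. A subsequence converges in
$L^1_{\rm loc}$ to a function $v$ with $dd^cv\geq\eta$, where $\eta$ is
harmonic of norm 1. The degree of $\eta$ is nonnegative, because
$\deg L_i\geq k\mu$. Since $\tilde Z_0$ has codimension 2, the function $v$
and the inequality extend to $\tilde M$. The positive current $dd^cv-\eta$ has
mass at most $0$, so it vanishes. Then $\eta$ is exact, a contradiction.

So we may assume that $c_1(L_i)$ is constant, and that $L_i\to L$ in a compact
component of the Picard group. The $s_i$ are locally bounded, and a
subsequence converges to a nonzero holomorphic section $s$ of
$L^{-1}\otimes\Lambda^k\tilde\cE_0$. It extends to the double dual, which has
an admissible metric and degree $\leq0$. Hence $\deg L=k\mu$ and $s$ is
parallel. In particular $s$ has no zeros, and it is the Pl\"ucker vector of
the limit subbundle.
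\end{proof}

\begin{lemma}\label{orbits}
For $y\in\cY$ near $0$, the orbit $Gy$ is closed if and only if $\cT_y$ is
polystable.
\end{lemma}
\begin{proof}
We first show that if $y_i\to0$, then along a subsequence the closure of
$Gy_i$ contains a polystable point of $\cY$. By Lemma \ref{sub}, $\tilde\cE_i$
is semistable for large $i$. Take its socle filtration in the category of
semistable sheaves of slope $\mu$ modulo sheaves supported in codimension 2,
represented by saturated subsheaves. It is canonical, hence $SU(2)$-invariant,
and the double duals of its graded pieces are polystable of slope $\mu$. By
Lemma \ref{sub} it subconverges to an invariant parallel flag, whose
orthogonal projections lie in $\cA$.

After gauge transformations tending to the identity, the presentations $x_i$
over $K'$ are upper triangular for this flag. Conjugate them by a
one-parameter subgroup of $G$ which multiplies the off-diagonal blocks by
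positive powers of $t$. For $0<|t|\leq1$ we obtain small presentations
$x_i(t)$ of the same ideal triple. They tend to a block diagonal element
$x_i(0)$ as $t\to0$. Since $\cY$ is closed, $\Gamma(x_i(0))$ lies in $\cY$ and
in the closure of $Gy_i$. Its sheaf on $\tilde M$ is isomorphic over
$\tilde K$ to the double dual of the graded sheaf. By Lemma \ref{hartogs} this
holds globally, so it is polystable. It follows that small closed orbits are
polystable.

Conversely, let $\cT_y$ be polystable, and let $y'$ have least norm in the
closure of $Gy$. Then $y'\in\cY$, and $\cT_{y'}$ is polystable by the above.
By Lemma \ref{HK} both triples are direct sums of simple ones, with no
morphisms between nonisomorphic summands. Let $\epsilon\in\cA$ be the
projection onto a simple summand $\mathcal S$ of $\cT_y$. By Lemma
\ref{normal}(3),
$$\Hom(\mathcal S,\cT_{y''})=\{g\in\cA\epsilon:gc=c''g\}\qquad(y''\in\cY).$$
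The dimension is upper semicontinuous in $y''$. So $\mathcal S$ occurs in
$\cT_{y'}$ at least as often as in $\cT_y$. The ranks are equal, hence
$\cT_{y'}\cong\cT_y$ and $c'=gcg^{-1}$ for some $g\in G$. The component $\rho$
is constant on the closure of an orbit, so $y'=gy$.
\end{proof}

A polystable $y\in\cY$ defines a point of $\IV$. Indeed it has the first Chern
classes of $p_0$ by Theorem \ref{analytic}(2). It has a potential, so it has
the total energy of $p_0$ by Lemma \ref{charge}.

\begin{lemma}\label{cont}
If the $y_i$ are polystable and $y_i\to0$, then the corresponding points
$p_i\in\IV$ converge to $p_0$.
\end{lemma}
\begin{proof}
By Proposition \ref{compact} we may assume that
$p_i\to p_\infty=(\cT_\infty,C_\infty)$, and we must show $p_\infty=p_0$. The
current $T(p_\infty)$ is cohomologous to $\theta$. Make the choices of Section
3 for the ideal solution $(\cT_0\oplus\cT_\infty,C_0+C_\infty)$, and call the
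new compact sets $K$ and $K'$ again. The ideal triple $(\cT_i,C_i)$ has
presentations over $K'$ tending to $0$ relative to $p_0$, and others tending
to $0$ relative to $p_\infty$.

Normalize both as in Lemma \ref{normal}(2), with the same $D_j$ and $\psi_j$.
Let $u^i$ and $u'^i$ be the resulting isomorphisms (\ref{glue}). The map
$\delta$ respects the orthogonal block decomposition for
$\cT_0\oplus\cT_\infty$. So the direct sum is normal for $\cT_i\oplus\cT_i$.
Apply Lemma \ref{normal}(3), which does not involve potentials, to the
endomorphism sending the first copy of $\cT_i$ identically to the second. We
get $u^i=u'^ig_i$ with $g_i\in\Hom(\cT_0,\cT_\infty)$. Thus $g_i$ is a
parallel isomorphism, and $\cT_\infty\cong\cT_0$.

Since $g_i$ is parallel, $u^i$ and $u'^i$ define the same connection on
$\cE_i$ near $K$, hence the same class of potentials in $\cH^s(K)$. This class
converges both to that of $p_0$ and to that of $p_\infty$. The argument of
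Lemma \ref{hartogs}(2) now gives $C_\infty=C_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\cU$ be the set of $p\in\IV$ which have a presentation $x$ over $K'$ of
norm less than a small constant. It is an open neighborhood of $p_0$. Define
$$\sigma:\cU\to Q,\qquad\sigma(p)=\varpi(\Gamma(x)).$$
This is independent of $x$, since isomorphism classes are orbits. It is
continuous, since convergent sequences have convergent presentations. It is
injective by Lemma \ref{orbits}, since $\varpi$ separates closed orbits.

Let $w_i\to\varpi(0)$ in $Q$. The vectors $y_i$ of least norm over $w_i$ tend
to $0$ and are polystable. By Lemma \ref{cont} they define points $p_i\to p_0$,
and $\sigma(p_i)=w_i$ for large $i$. So $\sigma$ maps a compact neighborhood
of $p_0$ homeomorphically onto a neighborhood of $\varpi(0)$ in $Q$.

We next compare charts. Let $p_1$ be near $p_0$, with its own data
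$\cY_1,Q_1,\sigma_1$. Apply Theorem \ref{extend} at $p_1$ to a domain
containing $K'$, and compose with the isomorphism which presents $p_1$
relative to $p_0$. This gives presentations over $K'$, relative to $p_0$,
depending holomorphically on the points of $\cY_1$ near $0$. Composing with
$\varpi\circ\Gamma$ gives a holomorphic map $\cY_1\to Q$ which is constant on
isomorphism classes. It descends to $Q_1$, where it equals
$\sigma\circ\sigma_1^{-1}$. Thus the change of charts is a holomorphic
homeomorphism, and so it is an isomorphism of weak normalizations. The weak
normalizations of the charts therefore glue. Taking $p_1=p_0$ shows that the
structure is independent of all choices.

The set in Theorem \ref{analytic}(1) is closed, analytic and invariant. Its
image in $Q\times M$ is therefore analytic. Being closed, it contains a point
over $(w,x)$ exactly when $x$ is in the singular locus of the closed orbit
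over $w$. The same reasoning applies to $\{y:\dim\End(\cT_y)>1\}$, which is
analytic by Lemma \ref{normal}(3). This proves (1), and (2) follows from
Theorem \ref{analytic}(2).

If $p_0$ is smooth and irreducible, we may take $K=M$. Then $G=\CC^*$ acts
trivially, so $Q=\cY$. The map $y\mapsto x(y)$ is a holomorphic family of
pairwise nonisomorphic triples. Any holomorphic family of locally free triples
through $\cT_0$ has holomorphically varying potentials, by Green's operator,
and so maps holomorphically to $\cY$ by $\Gamma$. Hence $\cY$ is the reduced
Kuranishi space, which proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{closure}]
Fixing determinants defines an analytic subset of $\IV$. In it, the singular
solutions form an analytic set by Theorem \ref{main}(1) and Remmert's theorem,
and so do the reducible ones. The smooth type of the bundles is locally
constant. So the moduli space in question is a union of connected components
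of a Zariski open set. Its closure is a union of irreducible components.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bounded}]
The classes $c_1(\cE)$ and $[q(A)]$ are bounded and lie in lattices. So the
pairs $(\cE,0)$ lie in finitely many spaces $\IV$ with $r_2=0$, and their
singular loci are fibers of the compact analytic set in Theorem \ref{main}(1).
Restrict this set over an irreducible analytic subset of $\IV$. Over a dense
Zariski open part, each of its dominating components gives a continuous family
of cycles, whose volume is constant because $\omega$ is closed. Noetherian
induction proves (1). For (2), cover the spaces $\IV$ by finitely many
relatively compact parts of charts and use Theorem \ref{analytic}(3).
\end{proof}

\section{Extension theorems}

We now prove Theorems \ref{extend} and \ref{analytic}. The flat connection for
which a holomorphic frame $e$ is parallel is denoted by $\nabla^e$.

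\begin{lemma}\label{trace}
Let $\cV$ be a holomorphic bundle on $\Delta\times\PP^1$ with a holomorphic
frame $e$ over $\{|w|>\frac12\}$, and let $J$ be its jumping divisor. If a
connection $\nabla$ equals $\nabla^e$ over $\{|w|\geq\frac23\}$, then
$$\int_{\Delta\times\PP^1}w^jq(\nabla)=\sum_{w\in J}w^j\qquad(j\geq0).$$
\end{lemma}
\begin{proof}
By (\ref{cs}) the integral does not depend on $\nabla$. Take the Chern
connection of a metric for which $e$ is unitary over $\{|w|\geq\frac23\}$. By
\cite{BGS}, the Chern form of the Quillen metric on $\det R\pi_*\cV(-1)$ is
the $(1,1)$-part of $\pi_*(\mathrm{ch}(\cV(-1))\mathrm{Td}(\PP^1))$. For the
Fubini-Study metrics $\mathrm{ch}(\cO(-1))\mathrm{Td}(\PP^1)=1$, so this form
is $-\pi_*q(\nabla)$. The dual line bundle has a canonical section
$\vartheta$ with divisor $J$. Hence
$[J]-\pi_*q(\nabla)=dd^c\log\|\vartheta\|^2$. Over $\{|w|\geq\frac23\}$ the
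family is isometrically constant, so $\|\vartheta\|$ is constant there.
Integrate against $w^j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extend}]
For the moment we use the potential $R$ itself as a variable, instead of its
class. A quantity attached to small presentations is called {\em regular} if
it is the restriction of a holomorphic map from a neighborhood of $0$ in the
ambient Hilbert space to a Banach space. For sections we use continuous or
$C^k$ norms on compact sets, and sections of $\cE$ are read through $u$. A
regular holomorphic function is regular in all $C^k$ norms on smaller sets. In
Steps 1 to 4 we work in one box $B=B_\a$.

\medskip\noindent{\em Step 1: frames on the collar.}
Lemma \ref{frames} gives a regular frame $f$ near $f^0$ on the shell, and a
regular frame $e'$ near $e^0$ on $\{|w|\geq\frac12\}$. Write $e^0=f^0g^0$ and
$e'=fg'$ on the overlap. The loop $(g^0)^{-1}g'$ is near the identity. So it
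has a regular Birkhoff factorization $g_-g_+$, with $g_+$ holomorphic inside,
$g_-$ holomorphic outside, and $g_-(\infty)=1$. Then
$e=e'g_+^{-1}=fg^0g_-$ is the frame of $\bar\cE$ defined in Section 3, and it
is regular on $\{|w|\geq\frac12\}$. In particular $J+\pi_*C$ misses this set,
and it is the divisor of a monic polynomial $P(z,w)$.

\medskip\noindent{\em Step 2: the polynomial is regular.}
Let $\chi(w)$ vanish near $\{|w|\leq\frac12\}$ and equal 1 for
$|w|\geq\frac23$. Let $\nabla^*$ be a connection on $\bar\cE$, off $S$, which
equals $\nabla^e$ for $|w|\geq\frac23$ and
$\chi\nabla^e+(1-\chi)\nabla^f$ for $|\zeta|\geq\frac23$. Put
$R^*=R+\cs(\nabla^*,\nabla)$. With $\kappa$ as in Lemma \ref{hartogs}, define
\begin{equation}\label{moments}
\mu_j(z)=\int_{\{z\}\times\Delta\times\PP^1}
w^j\big((1-\kappa)q(\nabla^*)+\kappa\theta-\db\kappa\wedge R^*\big).
\end{equation}
This uses only the data on the collar, so it is regular. It does not change
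when a closed form on $M$ is added to $R$. By (\ref{pot}) and Stokes' theorem,
$\mu_j$ is the fiber integral of $w^j(q(\nabla^*)+[C])$, as a distribution in
$z$ off the projection of $S$. By Lemma \ref{trace} and continuity,
\begin{equation}\label{newton}
\mu_j(z)=\sum_{P(z,w)=0}w^j .
\end{equation}
The integer $\mu_0=\deg P$ is continuous in the presentation, so it equals
$\deg P^0$. By Newton's formulas $P$ is regular.

\medskip\noindent{\em Step 3: the meromorphic frame.}
Off $\pi(S)$, restriction to $\zeta=\infty$ gives an exact sequence
$$0\to\pi_*\bar\cE\to\cO^r\to R^1\pi_*\bar\cE(-1).$$
The last sheaf is the cokernel of a matrix whose determinant divides $P$, so
$P$ annihilates it. By reflexivity $Pe$ is holomorphic on all of $B$. The line
bundle $\det\bar\cE$ has degree $0$ on the fibers and is trivialized at
infinity, so $\det e$ is a frame of it everywhere. Hence $P^re$ and
$P^re^{-1}$ are holomorphic on $B$, where $e^{-1}$ is the dual frame.

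Written in the frame $f$, they are regular on the part $|w|\geq\frac12$ of the
shell. Cauchy's formula in $w$ shows that they are regular on the whole shell.
On each cylinder of (K2), use a frame from Lemma \ref{frames} and Cauchy's
formula from the rim. This shows that they are regular on these cylinders too.
Put $\nabla_\a=\nabla^e$ and $\nu=2r+1$. Since
$\nabla-\nabla_\a=(\nabla e)e^{-1}$, the form $P^\nu(\nabla-\nabla_\a)$ is
smooth on $B\setminus S$. It is regular on the collar and on the cylinders of
(K2).

\medskip\noindent{\em Step 4: a primitive of the potential.}
Fix a smooth form $\theta_\a$ with $\db\theta_\a=\theta$ near $B$, and put
$$\gamma=P^\nu\big(R+\theta_\a-\cs(\nabla,\nabla_\a)\big).$$
This current is $\db$-closed on $B\setminus S$, by (\ref{cs}), (\ref{pot}) and
$P[C]=0$. By Scheja's theorem $\gamma=\db\tilde b$ for a $(2,0)$-current
$\tilde b$ on a slightly larger box minus $S$. It is smooth wherever $\gamma$
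is. Subtracting a holomorphic form, we may assume that the Cauchy integral of
$\tilde b$ over the distinguished boundary of $B$ vanishes.

Let $\mathsf C$ denote the Cauchy integral over the circle in one variable,
and $\mathsf T$ the Cauchy transform over the disc. Inside the shell, repeated
use of the Cauchy-Pompeiu formula gives
$$\tilde b=\mathsf T_w\gamma_{\bar w}+\mathsf C_w\mathsf T_\zeta\gamma_{\bar\zeta}
+\mathsf C_w\mathsf C_\zeta\mathsf T_{z_1}\gamma_{\bar z_1}+\cdots,$$
where the subscripts on $\gamma$ denote the components of $\db\tilde b$. The
right side uses $\gamma$ only on the collar. So $\tilde b$ is regular inside
the shell. By the Cauchy-Pompeiu formula on the cylinders of (K2), it is
regular on $K_*\cap B(\frac34)$. Put $b_\a=\tilde b/P^\nu$.

\medskip\noindent{\em Step 5: transition data.}
The set $B_\a\cap B_\b$ is Stein. Fix smooth $(2,0)$-forms
$\theta_{\a\b}=-\theta_{\b\a}$ on it with
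$\db\theta_{\a\b}=\theta_\a-\theta_\b$, and put
\begin{gather*}
g_{\a\b}=e_\a^{-1}e_\b,\qquad\phi_\a=e_\a^{-1}\phi e_\a,\\
h_{\a\b}=b_\a-b_\b-\theta_{\a\b}-\ar(\nabla,\nabla_\a,\nabla_\b).
\end{gather*}
The potential cancels in $\db h_{\a\b}$, and the remaining terms cancel by
(\ref{cs}). Thus $(P_\a P_\b)^\nu h_{\a\b}$ is $\db$-closed off $S$, and so
holomorphic on $B_\a\cap B_\b$. The matrices $(P_\a P_\b)^rg_{\a\b}$ and
$P_\a^{2r}\phi_\a$ are also holomorphic. All three are regular on
$K_*\cap B_\a(\frac34)\cap B_\b(\frac34)$. By (K1) and Cauchy's formula they
are regular on $B_\a(\frac12)\cap B_\b(\frac12)$. They satisfy
\begin{equation}\label{cocycle}
\begin{gathered}
g_{\a\a}=1,\qquad g_{\a\b}g_{\b\lambda}=g_{\a\lambda},\qquad
\phi_\a g_{\a\b}=g_{\a\b}\phi_\b,\qquad h_{\a\b}=-h_{\b\a},\\
\sum_{\rm cyclic}(h_{\a\b}+\theta_{\a\b})=-\ar(\nabla_\a,\nabla_\b,\nabla_\lambda).
\end{gathered}
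\end{equation}
The last right side depends only on the $g_{\a\b}$.

\medskip\noindent{\em Step 6: reconstruction.}
Let $W$ be the complement of the union of the sets
$B_\a(\frac12)\setminus\{P_\a=0\}$. It contains the singular locus. By Lemma
\ref{boxes} it equals $Z_0$ for the zero presentation, and it misses $K'$ for
small ones. Any holomorphic data $(g,\phi,h)$ on these sets which satisfy
(\ref{cocycle}) define a locally free triple on $M\setminus W$. Given a
connection $\nabla'$ on it and a subordinate partition of unity $\chi_\b$, put
\begin{equation}\label{rebuild}
R'=\db\sum_\b\chi_\b\big(h_{\a\b}+\theta_{\a\b}+\ar(\nabla',\nabla_\a,\nabla_\b)\big)
-\theta_\a+\cs(\nabla',\nabla_\a).
\end{equation}
The terms in parentheses form a cocycle. By (\ref{cs}), $R'$ is independent of
$\a$ and $\db R'=q(\nabla')-\theta$. For the data of Step 5 and
$\nabla'=\nabla$, we get $R'=R-\db\sum\chi_\b b_\b$. Changing the connection
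changes (\ref{rebuild}) by the corresponding form $\cs$ and an exact form,
again by (\ref{cs}). So near $K'$ the form $R'$ is the restriction of a
potential for $\nabla'$.

Near $K'$ we can use one fixed partition of unity for all small presentations.
Put $v=\sum\chi_\a e_\a(e^0_\a)^{-1}$. In the frame $e_\b$ this is
$\sum\chi_\a g_{\b\a}(e_\a^0)^{-1}$. It is regular in all $C^k$ norms, and $v$
is the identity for the zero presentation. Take for $\nabla'$ the connection
with $(1,0)$-part $v\partial_{A_0}v^{-1}$. The presentation over $K'$ by $v$
is then regular in every Sobolev norm. By Step 3, $u^{-1}v(o)$ is regular.

Finally, $v$ and the class of $R'$ do not depend on the choice of the
potential $R$. By continuity the result is the same for every limit of
potentials. So we may substitute for $R-R_0$ the orthogonal lift of its class
in $\cH^s(K)$. This defines $\cI$. The holomorphy of the numerators in Step 5
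and the identities (\ref{cocycle}) survive this substitution, also by
continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{analytic}]
{\em Step 1: finite dimensionality.}
Put $\Psi_1(y)=\Gamma(\cI(x(y)))$. We may take $\cI$ with values in
$\XX^{s'+1}(K')$, so $d\Psi_1(0)$ is compact by Rellich's lemma. For
$y\in\cY$, the point $\Psi_1(y)$ is a normal form of the same ideal triple. By
Lemma \ref{normal}(3), $y=g\cdot\Psi_1(y)$, where $g\in G$ compares the two
gauges. The parallel endomorphism $g$ is determined by its value at $o$. By
Theorem \ref{extend} and Lemma \ref{normal}(2), this value is a holomorphic
function of $y$. Projecting it to $\cA$ gives a holomorphic map $g(y)\in G$,
defined near $0\in\YY$, with $g(0)=1$.

The map $\Psi(y)=g(y)\cdot\Psi_1(y)$ fixes $\cY$ pointwise and has compact
differential at $0$. So $1-\Psi$ is Fredholm, and its zeros near $0$ lie in a
finite dimensional submanifold $\cN$, which we take to be a small ball.

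Let $\hat\cY\subset\cN$ be the common zero set of all holomorphic functions on
$\cN$ which vanish on $\cY$. It is analytic, and every holomorphic identity on
$\cN$ which holds on $\cY$ holds on $\hat\cY$. In particular $\Psi(y)=y$ on
$\hat\cY$. It suffices to show that $\cI(x(y))$ is a presentation of an ideal
triple for small $y\in\hat\cY$, for then $y=\Psi(y)\in\cY$.

\medskip\noindent{\em Step 2: the sheaf.}
Let $y\in\hat\cY$. The polynomials $P_\a$ and the numerators of
$g_{\a\b},\phi_\a,h_{\a\b}$ are defined for $y$. They are holomorphic and
satisfy (\ref{cocycle}). So we have a locally free triple on $M\setminus W$.
The set $W\cap N$ lies in
$$W_N=\{P_\a=0\text{ for all }\a\in I_N\}.$$
This has codimension at least 2 for small $y$, by Lemma \ref{boxes} and the
semicontinuity of dimension.

Fix $\a\in I_N$. On $N\setminus W_N$ the bundle is generated by the sections
$P_\b^re_\b$, $\b\in I_N$, and is embedded in $\cO^r$ by $P_\a^re_\a^{-1}$.
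So it is the restriction of the coherent subsheaf of $\cO_N^r$ generated by
the columns of the matrices $(P_\a P_\b)^rg_{\a\b}$. The double duals of these
sheaves glue, by uniqueness of reflexive extensions. Hence the triple extends
to a triple $\cT$ on $M$, with singular set $S\subset W$.

\medskip\noindent{\em Step 3: the cycle.}
Choose a connection $\nabla$ on $M\setminus S$ which equals the connection
$\nabla'$ of Step 6 above near $K'$. Formula (\ref{rebuild}) gives a smooth
form $R$ on $M\setminus W$ with $\db R=q(\nabla)-\theta$. The pair
$(\theta-q(\nabla),-R)$ defines a class
$\xi\in H^2_W(M\setminus S,\Omega^2)$ in relative Dolbeault cohomology. If
$\xi$ is the class of an effective cycle $C$ in $W$, then $(\cT,C)$ has a
potential equal to $R$ near $K'$, and we are done.

Holomorphic functions extend across $W$. So $\xi$ is the same thing as a
section of the sheaf $\cH^2_W(\Omega^2)$, which embeds in
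$\cH^2_{W_N}(\Omega^2)$ on $N$. By Scheja's theorem, such a section is
determined by its restriction to the complement of an analytic set of
codimension 3. It therefore suffices to prove that $\xi=n[W_N]$, for an
integer $n\geq0$, near each point $x\notin S$ at which $W_N$ is smooth of
codimension 2.

Let $x\in B_\a(\frac12)$. We vary the box by a small linear change of
coordinates, and by multiplying $f$ by a function of $\zeta$ near the
identity. For each varied box, compute the moments (\ref{moments}) from
$\cI(x(y))$. They are holomorphic on a ball $\cN$ which does not depend on the
small variation. On $\cY$ they are the power sums of $\deg P^0_\a$ complex
numbers, by (\ref{newton}). This is a system of polynomial identities, so it
holds for our $y$.

Choose the coordinates generically, so that the following hold. The slice
$\Sigma=\{z=z(x)\}$ misses $S$, meets the compact sets $W_{N'}\cap\bar N'$ in
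finitely many points, and is transverse to $W_N$ at $x$. The $\zeta$-disc
through $x$ meets $W$ nowhere else. The summands of $\bar\cE$ have degree $0$
on the fiber through $x$, so a small change of $f$ makes them trivial there.
All these conditions persist for nearby coordinates and nearby points of
$W_N$.

For $x'\in\Sigma\cap W$ and $h$ holomorphic near $x'$, let $\Res_{x'}(h)$ be
the limit of the integrals of $hR$ over small spheres in $\Sigma$ about $x'$.
This is the pairing of $h$ with the restriction of $\xi$ to $\Sigma$. It is an
analytic functional carried by $x'$, and it does not depend on the connection.
Stokes' theorem and Lemma \ref{trace} give
$$\mu_j(z(x))=\sum_{w\in J\cap\Sigma}w^j+\sum_{x'}\Res_{x'}(w^j).$$
Multiply by $t^{-j-1}$ and sum over $j$. The left side is a rational function
of $t$ with simple poles and positive integer residues. On the right side,
only $\Res_x((t-w)^{-1})$ can be singular at $t=w(x)$, and it is holomorphic
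elsewhere and vanishes at infinity. Hence $\Res_x(w^j)=n\,w(x)^j$ for all $j$,
where $n=\Res_x(1)$ is a nonnegative integer.

Keeping $\Sigma$ fixed, let $w$ range over an open set of linear forms. Their
powers span the polynomials, so $\Res_x=n\delta_x$. The integer $n$ is
continuous in the point and the slice, hence locally constant. Now take local
coordinates $(z,u_1,u_2)$ with $W_N=\{u_1=u_2=0\}$. A section of
$\cH^2_{W_N}(\Omega^m)$ is a series in negative powers of $u_1$ and $u_2$,
whose coefficients are its residues on the slices. So
$dz\wedge(\xi-n[W_N])=0$ near $x$. As the coordinates vary in an open set, the
forms $dz$ span the constant $(m-2,0)$-forms. Therefore $\xi=n[W_N]$, and
$\hat\cY=\cY$ near $0$.

\medskip\noindent{\em Step 4: the remaining assertions.}
For $y\in\cY$, the polynomial of each varied box is holomorphic in $y$ and
vanishes on $Z(y)$. If $x\notin Z(y)$, we can vary the box so that the disc
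through $x$ misses $Z(y)$ and $\bar\cE$ is trivial on its fiber. Then the
polynomial does not vanish at $x$. So these polynomials define the set in (1).

For each summand, $\det g_{\a\b}$ is holomorphic and nowhere zero on
$B_\a(\frac12)\cap B_\b(\frac12)$. It depends holomorphically on $y$ off
$\{P_\a P_\b=0\}$, hence everywhere by Cauchy's formula. This proves (2).

For (3), perform Step 2 on $\cY'\times M$, with $y$ as a parameter. The
resulting sheaf restricts to $\cE_y$ off a set of codimension 2 in each fiber.
\end{proof}

\end{document}
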